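\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{times}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Xfam}{\mathcal{X}}

\title{Spider covers for node-weighted Steiner trees\\ within one of the degree bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the degree-bounded node-weighted Steiner tree problem, every node $v$ of a graph has a weight and a degree bound $b(v)$. The task is to connect $k$ given terminals by a tree of minimum weight that obeys the bounds. The best known result, due to Ravi, Marathe, Ravi, Rosenkrantz, and Hunt (STOC 1993, Algorithmica 2001), is an $O(\log k)$-approximation in which the degree of $v$ is $O(b(v)\log k)$. We give a deterministic polynomial-time $O(\log k)$-approximation in which the degree of $v$ is at most $b(v)+1$. Unless $\mathrm{P}=\mathrm{NP}$, the degree guarantee is optimal and the weight guarantee is optimal up to a constant factor. The result also holds with edge costs and with penalties. For Steiner forests, and more generally for proper functions, we obtain an $O(\log k)$-approximation with degrees $b(v)+O(\log k)$. Our algorithms greedily choose spiders whose legs form a flow. The flow rearranges the current solution, and thereby takes back degree that earlier iterations have spent.
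\end{abstract}

\section{Introduction}
\subsection{Problem}

The \emph{degree-bounded node-weighted Steiner tree problem} asks for a cheap network when each node has both a price and a limit on its number of links. An instance consists of a simple undirected graph $G=(V,E)$, non-negative rational node weights $w$, positive integer degree bounds $b$, and a set of $k\geq 2$ \emph{terminals}. A solution is a tree $T$ in $G$ that contains all terminals and satisfies $\deg_T(v)\leq b(v)$ for each $v\in V(T)$. We wish to minimize $w(V(T))$, where $w(X)$ stands for $\sum_{v\in X}w(v)$.

Deciding whether a solution exists includes the Hamiltonian path problem, so an efficient algorithm must be allowed to exceed the bounds. Let $\OPT$ denote the optimal value among the solutions that obey the bounds exactly. An \emph{$(\alpha,\beta(v))$-approximation algorithm} runs in polynomial time and, whenever $\OPT$ is finite, returns a network that has the required connectivity, objective value at most $\alpha\cdot\OPT$, and degree at most $\beta(v)$ at each node $v$.

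We study two generalizations as well. In the \emph{prize-collecting} version, each node has a penalty $\pi(v)\in[0,\infty]$, and a root $r$ with $\pi(r)=\infty$ is specified. A solution is any tree $T$ that contains $r$ and obeys the bounds, and its objective value is $w(V(T))+\pi(V\setminus V(T))$. The terminals are the nodes of positive penalty. The Steiner tree problem is the case in which all penalties are $0$ or $\infty$.

The second generalization is defined by a \emph{proper function}~\cite{GW95}. This is a function $\phi\colon 2^V\to\{0,1\}$, given by an oracle, such that $\phi(\emptyset)=0$, $\phi(X)=\phi(V\setminus X)$ for all $X$, and $\phi(X\cup Y)\leq\max\{\phi(X),\phi(Y)\}$ for all disjoint $X$ and $Y$. A solution is a set $F\subseteq E$ that obeys the bounds and has an edge leaving each $X$ with $\phi(X)=1$. Its weight is $w(V(F))$, where $V(F)$ is the set of nodes incident to $F$. The terminals are the nodes $v$ with $\phi(\{v\})=1$. This version includes the Steiner forest problem.

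\subsection{Related work}

Node weights and degree bounds are each well understood when the other is absent. For node weights, Klein and Ravi~\cite{KR95} obtained a $2\ln k$-approximation. Their algorithm repeatedly buys a \emph{spider}, which consists of a head node and paths from the head to several components of the current solution. It chooses the spider by comparing its weight with the number of components that it merges. Guha and Khuller~\cite{GK99} improved the leading constant to about $1.35$. Logarithmic ratios are also known with penalties~\cite{BHL13,KSS13}. The problem contains set cover, and hence the ratio $(1-\epsilon)\ln k$ is NP-hard to achieve for every fixed $\epsilon>0$~\cite{KR95,DS14}.

For degree bounds without weights, F\"urer and Raghavachari~\cite{FR94} found a Steiner tree whose maximum degree exceeds the optimum by at most one. With edge costs, a spanning tree of cost at most $\OPT$ can be found with degrees $b(v)+2$, as shown by Goemans~\cite{Goemans06}, and even with degrees $b(v)+1$, as shown by Singh and Lau~\cite{SL15}. For Steiner trees and forests with edge costs, the $(2,2b(v)+3)$-approximation of Lau, Naor, Salavatipour, and Singh~\cite{LNSS09} was improved to $(2,b(v)+3)$ by Lau and Singh~\cite{LS13}. One can apply these algorithms to node weights by charging each weight to all incident edges, but this loses a factor of $\max_v b(v)$.

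The problem with both node weights and degree bounds was studied by Ravi, Marathe, Ravi, Rosenkrantz, and Hunt~\cite{RMRRH93,RMRRH01}. They gave an $(O(\log k),O(b(v)\log k))$-approximation algorithm, and extended it to one-connected networks such as Steiner forests. To our knowledge this guarantee has not been improved. In particular, it has been open whether a logarithmic ratio can be combined even with a constant-factor violation of the bounds. Algorithms for degree-bounded directed Steiner trees do not answer this question: the algorithm of Guo et al.~\cite{GKLLVX20} takes quasi-polynomial time and exceeds the bounds by a factor of $O(\log^2|V|)$.

\subsection{Our results}

We give a deterministic $(7H_{k-1},b(v)+1)$-approximation algorithm for the degree-bounded node-weighted Steiner tree problem, where $H_j=\sum_{i=1}^j1/i$. The same guarantee holds for the prize-collecting version. By the hardness results above, neither the additive one nor the logarithmic order of the ratio can be improved unless $\mathrm{P}=\mathrm{NP}$, even if the other guarantee is given up. Edge costs can be modeled by node weights, and we are not aware of an earlier logarithmic ratio with degrees $b(v)+1$ even for edge-weighted Steiner trees.

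For proper functions we give an $(O(\log k),b(v)+O(\log k))$-approximation algorithm. This makes the logarithmic violation additive instead of multiplicative, although we do not obtain a constant violation. Table~\ref{table.results} compares these results with the earlier ones.

\begin{table}[t]
\centering
\caption{Approximation ratios and degree guarantees}
\label{table.results}
\begin{tabular}{llll}
\toprule
 & ratio & degree of $v$ & \\
\midrule
{\bf edge costs}&&&\\
spanning tree & $1$ & $b(v)+1$ & Singh and Lau~\cite{SL15}\\
Steiner tree and forest & $2$ & $b(v)+3$ & Lau and Singh~\cite{LS13}\\
\midrule
{\bf node weights}&&&\\
Steiner tree and forest & $O(\log k)$ & $O(b(v)\log k)$ & Ravi et al.~\cite{RMRRH93,RMRRH01}\\
(prize-collecting) Steiner tree & $7H_{k-1}$ & $b(v)+1$ & Theorem~\ref{thm.tree}\\
Steiner forest, proper functions & $O(\log k)$ & $b(v)+O(\log k)$ & Theorem~\ref{thm.forest}\\
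\bottomrule
\end{tabular}
\end{table}

A greedy algorithm that only adds edges may spend the whole bound of a node each time the number of components is halved. This is the source of the factor $\log k$ in the degrees. Our algorithm keeps all degrees at most $b(v)+1$ throughout, and it moves old edges to make room for new ones. We show that it can always reduce the number $q$ of components at a cost of at most $7\,\OPT/(q-1)$ per component removed. The proof has three ingredients.

\subsubsection*{Labels for releasing degree}
F\"urer and Raghavachari~\cite{FR94} group nodes into clusters, inside each of which the degree of any one node can be lowered by edge exchanges. We use a weighted form of their procedure, in which each node receives a label that bounds the cost of these exchanges. The labels are computed in the manner of Knuth's generalization of Dijkstra's algorithm~\cite{Knuth77}. Bhattacharya, Farokhnejad, and Wang~\cite{BFW26} also run the procedure of~\cite{FR94} on a forest of bounded degree whose components are gradually merged. They combine it with ideas from blocking flows to obtain a faster algorithm for unweighted spanning trees.

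\subsubsection*{Spiders whose legs form a flow}
An expensive node is worth buying only if it merges many components. Each merge may need a long sequence of exchanges, and these sequences must be compatible. We describe them by a flow that leaves the head, enters leaf clusters, and climbs the current forest. Flow conservation keeps the degrees within their limits. Any cycle created by the exchanges is a residual cycle, and it can be cancelled at no cost. The use of a flow inside a greedy step resembles set cover with hard capacities~\cite{Wolsey82,CN06}.

\subsubsection*{Bound on the minimum density}
An optimal tree suggests an edge entering each leaf cluster. Such an edge may be unusable, either because its end in the cluster has a large label or because it comes from another cluster. To control both failures, the analysis runs the labeling procedure a second time on the edges of the optimal tree. This gives one fixed set of entering edges whose ends in the clusters have total label at most $\OPT$. An averaging argument then finds a stage of the first run at which few leaf clusters fail, and a cut argument produces a large flow.

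\subsection{Roadmap}
Section~\ref{sec.prelim} defines partial solutions and the objects with which we compare them. Section~\ref{sec.label} describes the labeling procedure, and Section~\ref{sec.flow} constructs spiders from flows. Section~\ref{sec.density} proves that a cheap improvement always exists. The approximation algorithms are given in Section~\ref{sec.algorithm}, and Section~\ref{sec.conclusion} lists the remaining questions.

\section{Preliminaries}\label{sec.prelim}

Sections~\ref{sec.prelim}--\ref{sec.density} concern a graph $G=(V,E)$ with weights $w$, penalties $\pi$, and bounds $b$.

\subsection{Partial trees and moves}

It is convenient to join the components of a forest through an artificial node $\rho\notin V$. A \emph{partial tree} is a tree $T$ with $\rho\in V(T)\subseteq V\cup\{\rho\}$ such that
\begin{itemize}
\item every edge of $T$ that is not incident to $\rho$ belongs to $E$, and
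\item $\deg_T(v)\leq b(v)+1$ for each $v\in V(T)\setminus\{\rho\}$.
\end{itemize}
An edge $\rho v$ counts toward the degree of $v$. We write $q(T)=\deg_T(\rho)$, which is the number of components of $T-\rho$. We root $T$ at $\rho$. For a node $x\neq\rho$ of $T$, the set consisting of $x$ and its descendants is denoted by $T_x$. For a node set $A$, we write $T[A]$ for the subgraph of $T$ induced by $A\cap V(T)$.

A \emph{move} replaces $T$ by a partial tree $T'$ with $q(T')<q(T)$. Its \emph{gain} is $q(T)-q(T')$, its \emph{cost} is
\[
w(V(T')\setminus V(T))+\pi(V(T)\setminus V(T')),
\]
and its \emph{density} is the cost divided by the gain.

\subsection{Guides}

The next definition lists the properties of an optimal solution that we need. It lets us treat trees and forests with one argument. Let $D$ be a simple digraph with $V(D)\subseteq V$ in which each arc is an orientation of an edge of $G$; both orientations of an edge may be present. Let $Z\subseteq V$. We call $(D,Z)$ a \emph{guide} for $T$ if the following conditions hold.
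\begin{description}
\item[(G1)] The out-degree of a node $v$ in $D$ is at most $b(v)-1$ if $v\notin Z$, and at most $b(v)$ if $v\in Z$.
\item[(G2)] Let $X\subseteq V\setminus Z$. If $X\cap V(T)=T_x$ for some $x$, and $T_x\cap V(D)\neq\emptyset$, then an arc of $D$ enters $X$.
\end{description}
For $v\in V$, define
\[
\sigma(v)=\begin{cases}
w(v)&\text{if $v\in V(D)\setminus V(T)$,}\\
\pi(v)&\text{if $v\in V(T)\setminus V(D)$,}\\
0&\text{otherwise,}
\end{cases}
\]
and let $\sigma(\rho)=0$. The \emph{cost} of the guide is $\sigma(V)$.

\begin{lemma}\label{lem.guide}
In the prize-collecting problem, every partial tree has a guide with $|Z|=1$ and cost at most $\OPT$.
\end{lemma}
\begin{proof}
Let $D$ be an optimal tree oriented away from $r$, and let $Z=\{r\}$. Each node of $D$ other than $r$ has an entering arc, which gives (G1). A set that meets $V(D)$ and avoids $r$ is entered by an arc, which gives (G2). The cost is at most $w(V(D))+\pi(V\setminus V(D))=\OPT$.
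\end{proof}

\section{Labeling procedure}\label{sec.label}

Fix a partial tree $T$ with $q=q(T)\geq 1$. We define capacities by
\[
c(\rho)=q,\qquad c(v)=b(v)+1\ \text{ for $v\in V(T)\setminus\{\rho\}$},\qquad c(v)=2\ \text{ for $v\in V\setminus V(T)$}.
\]
Note that $c(v)\leq b(v)+1$ for all $v\in V$.

During the procedure each node is \emph{open} or \emph{closed}, and $T$ does not change. Initially, the nodes $v\in V(T)$ with $\deg_T(v)<c(v)$ are open and have the \emph{label} $\lambda(v)=0$. All other nodes, including $\rho$, are closed. Hence a closed node $m\in V(T)\setminus\{\rho\}$ always has exactly $b(m)\geq1$ children.

Every open node $v$ has an open \emph{anchor} $a(v)\in V(T)$, where $a(v)=v$ if $v\in V(T)$. Consider the subgraph of $T$ induced by the open nodes. For each of its components, the set of open nodes anchored in that component is called a \emph{cluster}. Thus $T[A]$ is a tree for each cluster $A$, and no edge of $T$ joins two clusters.

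Nodes are opened by events of three types.
\begin{description}
\item[Grow:] An edge $uz\in E$ joins an open node $u$ to a closed node $z\notin V(T)$. The \emph{key} of this event is $\lambda(u)+w(z)$. It opens $z$ and sets $a(z)=a(u)$. We call $u$ the \emph{predecessor} of $z$.
\item[Link:] An edge $uv\in E$ joins open nodes in distinct clusters. The key is $\lambda(u)+\lambda(v)$. The event opens all closed nodes on the path of $T$ between $a(u)$ and $a(v)$.
\item[Drop:] A closed node $m\in V(T)$ has a child $x$ such that all nodes of $T_x$ are open. The key is $\pi(T_x)$. The event opens $m$.
\end{description}
The procedure repeatedly executes an available event of minimum key, and gives this key as a label to the nodes that the event opens. It stops when $\rho$ has been opened or when no event of finite key is available. A node that is never opened has label $\infty$. Each event opens at least one node, so there are at most $|V|+1$ events. Clusters only grow and merge.

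For a real number $t$ with $0\leq t<\lambda(\rho)$, \emph{stage $t$} is the first state in which no event of key at most $t$ is available.

\begin{lemma}\label{lem.stage}
The keys of the executed events are non-decreasing. Hence a node $v$ is open at stage $t$ if and only if $\lambda(v)\leq t$. Moreover, the following hold at stage $t$.
\begin{enumerate}
\item[\rm (i)] If $uz\in E$, $z\notin V(T)$, and $\lambda(u)+w(z)\leq t$, then $z$ is open.
\item[\rm (ii)] If $uv\in E$ and $\lambda(u)+\lambda(v)\leq t$, then $u$ and $v$ are in the same cluster.
\item[\rm (iii)] If all nodes of $T_x$ are open and $\pi(T_x)\leq t$, then the parent of $x$ is open.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that an event of key $t'$ makes another event available. If the latter is a Grow or Link event, then an end of its edge has just received the label $t'$, so its key is at least $t'$. If it is a Drop event for $T_x$, then $T_x$ contained a closed node beforehand. A deepest such node has a child $y$, and the Drop event for $T_y$ was available. Hence $t'\leq\pi(T_y)\leq\pi(T_x)$. This proves the first claim. If one of (i)--(iii) failed, an event of key at most $t$ would be available.
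\end{proof}

We now show that a label bounds the cost of releasing one unit of degree. For a cluster $A$ and $x\in A$, let $e_A(x)$ be the number of edges of $T$ joining $x$ to a node outside $A$. A \emph{release} of $v\in A$ is a tree $Q$ with $v\in V(Q)\subseteq A$ and $E(Q)\subseteq E\cup E(T)$ such that
\begin{description}
\item[(R1)] $Q$ contains every $x\in A$ with $e_A(x)>0$;
\item[(R2)] $\deg_Q(x)+e_A(x)\leq c(x)$ for every $x\in V(Q)$, and the inequality is strict for $x=v$;
\item[(R3)] $w(V(Q)\setminus V(T))+\pi((A\cap V(T))\setminus V(Q))\leq\lambda(v)$.
\end{description}
By (R1), if we replace $T[A]$ by $Q$ and keep the edges of $T$ leaving $A$, then we again have a tree. Such replacements in distinct clusters do not interfere with one another.

\begin{lemma}\label{lem.release}
At every moment of the procedure, each open node has a release in its current cluster. These releases can be computed in polynomial time.
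\end{lemma}
\begin{proof}
Initially $T[A]$ is a release of every node of $A$. We update the releases after each event.

A Grow event on $uz$ keeps all old releases valid. Adding the edge $uz$ to a release of $u$ gives a release of $z$, because $z$ then has degree $1<c(z)$.

After a Link or Drop event, the newly opened nodes lie in one cluster $A'$, which is the union of these nodes and some old clusters. The other clusters are unchanged. If $v$ lies in an old cluster $A\subseteq A'$, we start from $T[A']$ and replace $T[A]$ by the old release of $v$. The left-hand side of (R2) is unchanged for the nodes of that release, and it equals $\deg_T(x)$ for any other node $x$. Thus we obtain a release of $v$ in $A'$.

Let $m$ be opened by a Link event on $uv$, and let $A_u$ and $A_v$ be the old clusters of $u$ and $v$. In $T[A']$, replace $T[A_u]$ and $T[A_v]$ by the releases of $u$ and $v$, and add the edge $uv$. The strict inequalities in (R2) leave room for this edge. The resulting graph has a unique cycle. This cycle passes through $m$, since $m$ lies between $A_u$ and $A_v$ in $T$. Deleting an edge of the cycle at $m$ gives a tree that satisfies (R1) and (R2) for $m$. It satisfies (R3) because $\lambda(m)=\lambda(u)+\lambda(v)$.

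Finally, let $m$ be opened by a Drop event for $T_x$. Then $T_x\cup\{m\}\subseteq A'$, so $e_{A'}$ vanishes on $T_x$. Hence $T[A']-T_x$ is a release of $m$.
\end{proof}

Suppose that $\lambda(\rho)$ is finite, and let $A$ be the final cluster of $\rho$. Replacing $T[A]$ by a release of $\rho$ is a move of cost at most $\lambda(\rho)$. We call it the \emph{direct move}.

\section{Computing spiders by flows}\label{sec.flow}

Fix a stage $t$, and let $W$ be the set of closed nodes in $V(T)\setminus\{\rho\}$. Let $\bar T$ be the rooted tree obtained from $T$ by contracting $T[A]$ for every cluster $A$. Its nodes are $\rho$, the nodes of $W$, and the clusters. In $\bar T$, the root has $q$ children and each $m\in W$ has $b(m)$ children. Hence every node without children is a cluster, and we call it a \emph{leaf cluster}. A leaf cluster $A$ satisfies $A\cap V(T)=T_x$ for a node $x$ whose parent is closed.

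We define a network $N_t$ on the nodes of $\bar T$ and the closed nodes outside $T$. It has two kinds of arcs, all of capacity one.
\begin{itemize}
\item Each node of $\bar T$ other than $\rho$ has an \emph{upward arc} of cost zero to its parent. This arc represents an edge of $T$.
\item For each edge $uv\in E$ such that $u$ is closed and $v$ lies in a leaf cluster $A$, there is an \emph{entry arc} from $u$ to $A$ of cost $\lambda(v)$. This arc represents $uv$.
\end{itemize}
No arc leaves $\rho$, and no arc enters a closed node outside $T$.

\begin{lemma}\label{lem.spider}
Let $h\notin V(T)$ be closed at stage $t$, and let $2\leq f\leq b(h)$. Given an integral flow of value $f$ and cost $C$ from $h$ to $\rho$ in $N_t$, we can compute in polynomial time a move of gain $f-1$ and cost at most $w(h)+C$. In the resulting tree $T'$, each node of $V(T')\setminus V(T)$ other than $h$ has degree at most two, and $\rho h$ is the only new edge at $\rho$.
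\end{lemma}
\begin{proof}
We give a pointer to every node $x\neq\rho$ of $\bar T$. If the upward arc of $x$ carries no flow, the pointer follows this arc to the parent of $x$. Otherwise some arc entering $x$ carries flow, and the pointer follows one such arc backward. In addition, $h$ points to $\rho$. All pointers end in $V(\bar T)\cup\{h\}$, and no arc is used by two pointers.

Suppose that the pointers contain a directed cycle. It contains neither $\rho$ nor $h$. It traverses arcs without flow forward and arcs with flow backward, so it is a cycle of the residual network. It cannot consist of upward arcs alone, because $\bar T$ is a tree. Thus it uses an entry arc, and it uses every entry arc on it backward. Sending one unit around the cycle preserves the flow value, does not increase the cost, and decreases the number of entry arcs that carry flow. We repeat this operation, choosing the pointers anew, until they have no cycle. They then form a spanning tree on $V(\bar T)\cup\{h\}$.

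We expand this tree to $T'$. The pointer of $h$ becomes the edge $\rho h$, and every other pointer becomes the edge represented by its arc. A leaf cluster $A$ has only one leaving arc, so at most one of its entry arcs carries flow. If there is such an arc and it represents $uv$ with $v\in A$, we replace $A$ by a release of $v$. Every other cluster $A$ is replaced by $T[A]$. By (R1) the result $T'$ is a tree, and by (R3) the cost of passing from $T$ to $T'$ is at most $w(h)+C$.

It remains to check the degrees. The edges of $T'$ leaving a cluster are edges of $T$ and at most one further edge, which is attached to the released node. Hence (R2) gives $\deg_{T'}(x)\leq c(x)$ for each node $x$ of $T'$ in a cluster. Let $m\in W$, and suppose that $i$ units of flow pass through $m$. All of them arrive on upward arcs. Therefore $m$ is pointed to by $b(m)-i$ children whose upward arcs carry no flow, and by at most $i$ nodes that receive flow from $m$. Counting its own pointer, $m$ has degree at most $b(m)+1$. The degree of $h$ is at most $f+1\leq b(h)+1$. Finally, $\rho$ is pointed to by $h$ and by exactly $q-f$ of its former children. Thus $q(T')=q-(f-1)$.
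\end{proof}

We call such a move a \emph{spider move} with \emph{head} $h$. The \emph{candidates} for $T$ are the direct move, if it exists, and one spider move for each triple of a stage, a head $h$, and a value $f$ for which a flow as in Lemma~\ref{lem.spider} exists. For each triple we use an integral flow of minimum cost. There are at most $|V|+1$ distinct stages and $f\leq q$, so all candidates can be computed in polynomial time. Each candidate has the following property.
\begin{description}
\item[(C)] Every new node other than the head has degree at most two, and an edge can be added at $\rho$ only to the head. (The direct move has no head.)
\end{description}

\section{Bound on the minimum density}\label{sec.density}

This section proves that a cheap guide forces the existence of a cheap candidate.

\begin{theorem}\label{thm.density}
Let $T$ be a partial tree, and let $L>0$ be a real number. Suppose that $T$ has a guide $(D,Z)$ of cost at most $L$ with $|Z|<q(T)$, and let $\mu=L/(q(T)-|Z|)$. Then the candidates for $T$ include a direct move of density at most $7\mu$, or a spider move of density at most $6\mu$ whose head has weight larger than $2\mu$.
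\end{theorem}

Let $s=q-|Z|$, so that $\sigma(V)\leq L=s\mu$. If $\lambda(\rho)\leq7\mu$, the direct move proves the theorem. In the rest of the section we assume $\lambda(\rho)>7\mu$.

The \emph{reference run} is a second run of the labeling procedure on $T$, with three restrictions:
\begin{itemize}
\item a Grow or Link event is permitted only on an edge underlying an arc of $D$;
\item a Drop event for $T_x$ is permitted only if $T_x\cap V(D)=\emptyset$;
\item only events of key at most $2\mu$ are permitted.
\end{itemize}
It is used only in the analysis. We write $\lambda^*$ for its labels, and we call its final clusters the \emph{reference clusters}. Its keys are non-decreasing by the proof of Lemma~\ref{lem.stage}, since $T_y\subseteq T_x$ avoids $V(D)$ whenever $T_x$ does. The word ``stage'' always refers to the unrestricted run.

\begin{lemma}\label{lem.reference}
The following statements hold.
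\begin{enumerate}
\item[\rm (i)] $\lambda^*(v)\leq\sigma(X)$ for each reference cluster $X$ and each $v\in X$.
\item[\rm (ii)] $\lambda(v)\leq\lambda^*(v)$ for each node $v$. In particular, the reference run does not open $\rho$, and so it ends with no permitted event available.
\item[\rm (iii)] If $4\mu\leq\theta\leq7\mu$, then each reference cluster is contained in one cluster of stage $\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We prove the inequality for the current clusters by induction on the events. The initial labels are zero. A Grow event adds to a cluster a new node $z\in V(D)\setminus V(T)$, and $\sigma(z)=w(z)$. The key of a Link event is the sum of two labels from two disjoint clusters, both of which become part of the new cluster. The key of a Drop event is $\pi(T_x)=\sigma(T_x)$, and the new cluster contains $T_x$.

(ii) Both runs have the same initial state. Consider an event of the reference run with key $t\leq 2\mu$, and assume the claim for the nodes opened before it. We show that the nodes it opens are open at stage $t$. For a Grow event this follows from Lemma~\ref{lem.stage}(i). For a Drop event, each $y\in T_x$ has $\lambda(y)\leq\lambda^*(y)\leq t$, and Lemma~\ref{lem.stage}(iii) applies.

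Consider a Link event on $uv$. Follow the predecessors of the reference run from $u$ and from $v$ back to their anchors. Together with $uv$, this gives a path $x_0,x_1,\ldots,x_{l+1}$ in $G$ whose ends are the two anchors and whose inner nodes are outside $T$. We have
\[
t=\lambda^*(x_0)+\sum_{j=1}^{l}w(x_j)+\lambda^*(x_{l+1}).
\]
Applying Lemma~\ref{lem.stage}(i) repeatedly from each end of the path shows, for $0\leq i\leq l$, that
\[
\lambda(x_i)\leq\lambda^*(x_0)+\sum_{j=1}^{i}w(x_j)
\qquad\text{and}\qquad
\lambda(x_{i+1})\leq\lambda^*(x_{l+1})+\sum_{j=i+1}^{l}w(x_j).
\]
Hence $\lambda(x_i)+\lambda(x_{i+1})\leq t$. By Lemma~\ref{lem.stage}(ii), $x_0$ and $x_{l+1}$ are in one cluster of stage $t$. Therefore the whole path of $T$ between them is open at that stage.

(iii) Let $X$ be a reference cluster. By (ii), $\lambda(v)\leq2\mu$ for all $v\in X$. Thus the connected graph $T[X]$ is open at stage $\theta$, and it lies in one cluster. A node of $X\setminus V(T)$ and its predecessor in the reference run have labels summing to at most $4\mu$. They are in the same cluster by Lemma~\ref{lem.stage}(ii), and the claim follows.
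\end{proof}

Leaf reference clusters are defined as in Section~\ref{sec.flow}. Let $\Xfam$ be the family of leaf reference clusters $X$ such that $X\cap Z=\emptyset$ and $X\cap V(T)\cap V(D)\neq\emptyset$. For each $X\in\Xfam$, use (G2) to fix an arc $u_Xv_X$ of $D$ with $u_X\notin X$ and $v_X\in X$. Define the interval
\[
I_X=[\,\lambda(u_X),\ \lambda(u_X)+\lambda(v_X)\,),
\]
which is empty if $\lambda(u_X)=\infty$. By Lemma~\ref{lem.reference}, the total length of these intervals is at most $\sum_{X\in\Xfam}\sigma(X)\leq s\mu$. Hence some $\theta\in[4\mu,7\mu]$ belongs to at most $s/3$ of them. We fix such a $\theta$, and let $W$ and $\bar T$ refer to stage $\theta$.

A leaf cluster $A$ of stage $\theta$ is \emph{heavy} if $\sigma(A)>2\mu$. It is \emph{unlucky} if it contains some $X\in\Xfam$ with $\theta\in I_X$. It is \emph{good} if it is neither heavy nor unlucky and $A\cap Z=\emptyset$. There are at most $s/3$ unlucky clusters. Let $\nu$ denote the number of heavy ones.

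\begin{lemma}\label{lem.entry}
For each good cluster $A$, there is an arc $uv$ of $D$ such that $v\in A$, $u$ is closed at stage $\theta$, and $\lambda(v)\leq\sigma(A)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem.reference}(iii), each reference cluster that meets $A$ is contained in $A$. We first observe that each leaf reference cluster $X\subseteq A$ belongs to $\Xfam$. Otherwise $X\cap V(T)=T_y$ would avoid $V(D)$. Then $\pi(T_y)=\sigma(T_y)\leq\sigma(A)\leq2\mu$, and the Drop event for $T_y$ would be permitted and available at the end of the reference run.

Let $M$ be the set of nodes in $A\cap V(T)$ that the reference run leaves closed. Contract the reference clusters in $T[A]$. Since $A\cap V(T)$ is closed under taking descendants, we obtain a rooted tree in which each $m\in M$ has $b(m)$ children and each leaf is a leaf reference cluster. The number of leaves of this tree is at least
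\[
1+\sum_{m\in M}(b(m)-1).
\]
The arcs $u_Xv_X$ of these leaves are distinct. Since $M\cap Z=\emptyset$, (G1) shows that at most $\sum_{m\in M}(b(m)-1)$ arcs have their tails in $M$. Hence some leaf $X$ satisfies $u_X\notin M$. Put $u=u_X$ and $v=v_X$. Lemma~\ref{lem.reference} gives $\lambda(v)\leq\sigma(X)\leq\sigma(A)$.

Suppose that $u\in A$. If $u$ belongs to a reference cluster $X'$, then $X'\subseteq A$ and $X'\neq X$. Hence
\[
\lambda^*(u)+\lambda^*(v)\leq\sigma(X')+\sigma(X)\leq\sigma(A)\leq2\mu,
\]
and the reference run could execute a Link event on $uv$. If $u$ belongs to no reference cluster, then $u\notin M$ implies $u\in V(D)\setminus V(T)$. Hence $\lambda^*(v)+w(u)\leq\sigma(X)+\sigma(u)\leq\sigma(A)\leq2\mu$, and the reference run could execute a Grow event. Both cases contradict Lemma~\ref{lem.reference}(ii), so $u\notin A$.

If $u$ were open at stage $\theta$, it would be in a cluster other than that of $v$. Lemma~\ref{lem.stage} would give $\lambda(u)\leq\theta<\lambda(u)+\lambda(v)$, and $A$ would be unlucky. Therefore $u$ is closed.
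\end{proof}

Each arc given by Lemma~\ref{lem.entry} defines an entry arc of $N_\theta$. We \emph{select} one of them for each good cluster. Let $Y$ be the set of tails of selected arcs that lie outside $T$. If $h\in Y$ and $hv$ is selected, then Lemma~\ref{lem.stage}(i) gives
\begin{equation}\label{eq.head}
\sigma(h)=w(h)>\theta-\lambda(v)\geq 4\mu-2\mu=2\mu.
\end{equation}
The nodes of $Y$ are closed, so they lie in no cluster. Since $\sigma(V)\leq s\mu$, we obtain
\begin{equation}\label{eq.count}
|Y|+\nu\leq s/2.
\end{equation}

\begin{lemma}\label{lem.cut}
The upward arcs and the selected arcs support an integral flow from $Y$ to $\rho$ of value at least $2s/3-\nu$.
\end{lemma}
\begin{proof}
By the max-flow min-cut theorem, it suffices to show that at least $2s/3-\nu$ of these arcs enter any set $S$ with $\rho\in S\subseteq V(\bar T)$. Let $\ell$ be the number of leaf clusters in $S$, and let $B=\sum_{m\in W\cap S}(b(m)-1)$.

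Write $d(x)$ for the number of children of $x$ in $\bar T$. At most $|S|-1$ upward arcs have both ends in $S$. Hence the number of upward arcs entering $S$ is at least
\[
\sum_{x\in S}d(x)-(|S|-1)=1+\sum_{x\in S}(d(x)-1)\geq q+B-\ell .
\]

At most $|Z\setminus W|$ clusters meet $Z$. Thus at least $\ell-\nu-s/3-|Z\setminus W|$ leaf clusters in $S$ are good, and each of them receives a selected arc. By (G1), at most $B+|Z\cap W|$ selected arcs have their tails in $S$. Therefore the number of selected arcs entering $S$ is at least
\[
\ell-\nu-s/3-|Z|-B.
\]
The two lower bounds add up to $q-|Z|-s/3-\nu=2s/3-\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.density}]
Decompose the flow of Lemma~\ref{lem.cut} into arc-disjoint paths, discarding any cycles. For $h\in Y$, let $f_h$ be the number of paths that start at $h$, and let $C_h$ be their total cost. By (G1), $f_h\leq b(h)$. Let $Y'=\{h\in Y\colon f_h\geq2\}$. Using \eqref{eq.count}, we get
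\[
\sum_{h\in Y'}(f_h-1)\geq\sum_{h\in Y}(f_h-1)\geq\frac{2s}{3}-\nu-|Y|\geq\frac{s}{6}>0.
\]
Only the selected arcs contribute to the costs of the paths, so Lemma~\ref{lem.entry} yields
\[
\sum_{h\in Y'}(w(h)+C_h)\leq\sigma(Y)+\sum_{A\text{ good}}\sigma(A)\leq s\mu .
\]
Hence some $h\in Y'$ satisfies $w(h)+C_h\leq6\mu(f_h-1)$. The paths starting at $h$ form a flow of value $f_h$ in $N_\theta$. By Lemma~\ref{lem.spider}, the candidate for stage $\theta$, head $h$, and value $f_h$ has density at most $6\mu$. By \eqref{eq.head}, $w(h)>2\mu$.
\end{proof}

\section{Algorithms}\label{sec.algorithm}

\subsection{Steiner trees}

We can now prove the main theorem.

\begin{theorem}\label{thm.tree}
The prize-collecting degree-bounded node-weighted Steiner tree problem with $k\geq2$ terminals admits a deterministic $(7H_{k-1},b(v)+1)$-approximation algorithm.
\end{theorem}
\begin{proof}
Every tree pays either $w(v)$ or $\pi(v)$ for each node $v$. Subtracting $\min\{w(v),\pi(v)\}$ from both numbers therefore lowers all objective values by the same non-negative constant, and it creates no terminal. It suffices to prove the guarantee after this change. We may thus assume that all terminals have weight zero.

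The algorithm starts from the star that joins $\rho$ to all terminals. This is a partial tree with $q(T)\leq k$. While $q(T)\geq2$, the algorithm executes a candidate of minimum density. It then returns $T-\rho$.

By Lemma~\ref{lem.guide} and Theorem~\ref{thm.density}, a candidate exists in every iteration, and the chosen one has density at most $7\,\OPT/(q(T)-1)$. (If $\OPT=0$, let $L$ tend to zero and use the finiteness of the set of candidates.) In particular every move has finite cost, so $r$ remains in $T$ and $q(T)\geq1$. After at most $k-1$ moves we have $q(T)=1$. Then $T-\rho$ is a tree of $G$ that contains $r$ and has degrees at most $b(v)+1$.

The quantity $w(V(T)\setminus\{\rho\})+\pi(V\setminus V(T))$ is initially zero, and a move increases it by at most the cost of the move. A move that reduces $q(T)$ from $q$ to $q'\geq1$ costs at most
\[
7\,\OPT\cdot\frac{q-q'}{q-1}\leq7\,\OPT\cdot(H_{q-1}-H_{q'-1}).
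\]
These bounds sum to at most $7H_{k-1}\cdot\OPT$.
\end{proof}

\begin{corollary}\label{cor.tree}
The degree-bounded Steiner tree problem with non-negative costs on both nodes and edges admits a deterministic $(7H_{k-1},b(v)+1)$-approximation algorithm.
\end{corollary}
\begin{proof}
Subdivide each edge by a node whose weight is the cost of the edge and whose bound is two. Give penalty $\infty$ to the terminals and zero to the other nodes, and choose a terminal as $r$. Apply Theorem~\ref{thm.tree}, and delete the subdividing nodes that are leaves of the output.
\end{proof}

\subsection{Proper functions}

For a proper function, some components of a partial solution need no further connection, and they are not attached to $\rho$. Later moves may still have to pass through them. We let a move do so by buying extra degree at a price. The price of a node grows exponentially with its use, as in online routing~\cite{AAFPW97}. The few nodes whose prices are high receive hard bounds, and the spider moves take care of them.

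\begin{theorem}\label{thm.forest}
The degree-bounded node-weighted problem for a proper function with $k\geq2$ terminals admits a deterministic $(O(\log k),b(v)+O(\log k))$-approximation algorithm.
\end{theorem}

Every solution touches all terminals, so we may assume that their weights are zero. By scaling, we also assume that all weights are integers. A set $X$ is \emph{active} if $\phi(X)=1$, and \emph{inactive} otherwise. For disjoint sets $X$ and $X'$ we have
\begin{equation}\label{eq.proper}
\phi(X')=0\quad\Longrightarrow\quad\phi(X\cup X')=\phi(X).
\end{equation}
Indeed, $\phi(X\cup X')\leq\phi(X)$ holds by definition. The reverse inequality follows by symmetry, because $V\setminus X$ is the disjoint union of $X'$ and $V\setminus(X\cup X')$.

The algorithm maintains a set $Z\subseteq V$ of \emph{marked} nodes, and a graph $F$ on $V\cup\{\rho\}$ whose edges belong to $E$ or are incident to $\rho$. We call $F$ \emph{valid} if each of its components that does not contain $\rho$ is inactive and disjoint from $Z$. To \emph{prune} $F$ is to delete edges one at a time, keeping $F$ valid, for as long as possible. A pruned graph is a forest. We denote its component containing $\rho$ by $T$, and we write $q=\deg_F(\rho)$.

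\begin{lemma}\label{lem.prune}
A pruned valid graph $F$ has the following properties.
\begin{enumerate}
\item[\rm (i)] Each set $T_x$ that is disjoint from $Z$ is active.
\item[\rm (ii)] At most $k+|Z|$ nodes have degree three or more.
\item[\rm (iii)] If $Z=\emptyset$, then $q\neq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
If (i) failed, the edge from $x$ to its parent could be deleted. By \eqref{eq.proper}, the edge at an unmarked non-terminal leaf in $V$ could also be deleted. Hence $F$ has at most $k+|Z|+1$ leaves, which implies (ii). If $\rho$ has a single child $x$, then $V\setminus T_x$ is a union of inactive components. Thus $T_x$ is inactive, and (iii) follows from (i).
\end{proof}

Each node $v\in V$ also has a \emph{price} $p(v)\geq0$ and a \emph{budget} $\beta(v)\geq b(v)+2$. We will maintain $\deg_F(v)\leq\beta(v)$. Once a node is incident to an edge of $F$, we reset its weight to zero for the rest of the run.

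\paragraph{Auxiliary instance.}
Given a pruned valid $F$, call a node of $V$ \emph{priced} if it is neither marked nor isolated in $F$. We construct a graph $G'=(V',E')$ as follows.
\begin{itemize}
\item $G'$ contains the nodes and edges of $T-\rho$, and the isolated nodes of $F$ in $V$ with their current weights. For each such node $v$, let $\bar v=v$.
\item Each remaining component of $F$ is represented by one node of weight zero. This node is denoted by $\bar v$ for every $v$ in the component.
\item Each priced node $v$ has a \emph{port} $v'$, which is a new node of weight $p(v)$ adjacent to $\bar v$. For each other node $v\in V$, let $v'=v$.
\item For each $uv\in E$, the graph $G'$ contains the edge $u'v'$.
\end{itemize}
A marked node $v$ has the bound $\beta(v)-1$, a node $v$ isolated in $F$ has the bound $b(v)+1$, and all other nodes have the bound $|V'|+1$. The penalty is $\infty$ on $V(T)\setminus\{\rho\}$ and zero elsewhere. Since $\deg_F(v)\leq\beta(v)$ for all $v$, $T$ is a partial tree for this instance.

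\begin{lemma}\label{lem.forestguide}
In the auxiliary instance, $T$ has a guide $(D,Z)$ of cost at most $\OPT+p(V)$, where $Z$ is the set of marked nodes.
\end{lemma}
\begin{proof}
Let $F^*$ be an optimal solution. Let $V(D)$ consist of all nodes of $G'$ except those that are isolated in $F$ and lie outside $V(F^*)$. The arcs of $D$ are both orientations of $u'v'$ for each $uv\in F^*$, and both orientations of $v'\bar v$ for each priced $v$. The cost is at most $\OPT+p(V)$. A marked or isolated node $v$ has out-degree at most $b(v)$, which is smaller than its bound. All other bounds exceed $|V'|$. Hence (G1) holds.

Let $X\subseteq V'\setminus Z$ satisfy $X\cap V(T)=T_x$. The set $T_x$ is active by Lemma~\ref{lem.prune}(i). The set $\{v\in V\colon\bar v\in X\}$ is the union of $T_x$ and some inactive components of $F$, so it is active by \eqref{eq.proper}. Hence $F^*$ has an edge $uv$ with $\bar u\notin X$ and $\bar v\in X$. The sequence $\bar u,u',v',\bar v$, with repetitions omitted, is a path in $D$. One of its arcs enters $X$, which proves (G2).
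\end{proof}

Consider a candidate of finite cost in the auxiliary instance whose head, if any, is an isolated node of $F$. Let $T'$ be the tree that it produces. To \emph{apply} the candidate, we remove $E(T)\setminus E(T')$ from $F$, add $uv$ for each $uv\in E$ with $u'v'\in E(T')$, and add the edge from $\rho$ to the head if there is one.

The new graph is valid. Indeed, $V(T)\subseteq V(T')$ because the cost is finite, and $T'$ remains connected when each port $v'$ is identified with $\bar v$. Thus the new component of $\rho$ contains $V(T)$ and every old component touched by an added edge. The other components are unchanged.

The degree of $\rho$ drops by the gain of the candidate. The bounds of the auxiliary instance ensure that a marked or previously isolated node $v$ has degree at most $\beta(v)$. By (C), the degree of a priced node increases by at most two, and it increases only if the port of the node belongs to $T'$.

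\paragraph{Phases.}
The algorithm has a parameter $L>0$, which is meant to be at least $\OPT$. Put $\eta=1/140$ and $\delta=L/(8k^2)$. Initially $F$ joins $\rho$ to all terminals, $Z=\emptyset$, and $p(v)=0$ and $\beta(v)=b(v)+2$ for all $v$. While $q>0$, we execute the following \emph{phase}, in which $q_0$ denotes the value of $q$ at the start of the phase.
\begin{description}\setlength{\itemsep}{0pt}
\item[Step 1:] While there is an unmarked node $v$ with $p(v)>4L/q_0$, mark $v$, increase $\beta(v)$ by one, add the edge $\rho v$ if $v\notin V(T)$, and prune $F$.
\item[Step 2:] If $q-|Z|\leq q_0/2$, then unmark all nodes, prune $F$, halve all prices, and end the phase.
\item[Step 3:] In the auxiliary instance, find a candidate of density at most $28L/q_0$ that is direct or has a head of weight larger than $4L/q_0$. If there is none, abort the run.
\item[Step 4:] Apply the candidate and prune $F$. For each node $v$ that had a port in $T'$ and now has $\deg_F(v)\geq3$, increase $\beta(v)$ by two and replace $p(v)$ by $(1+\eta)p(v)+\delta$. Go to Step~1.
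\end{description}
After Step~1 every port has weight at most $4L/q_0$. Hence the head in Step~3 is an isolated node of $F$, and the candidate can be applied. By the discussion above, all steps preserve validity and the inequalities $\deg_F(v)\leq\beta(v)$. Until the nodes are unmarked, $q-|Z|$ never increases, and each move decreases it.

\begin{lemma}\label{lem.phase}
At all times $p(V)\leq L$. The moves of a phase cost at most $35L$ in total, and a completed phase ends with $q\leq3q_0/4$. If $L\geq\OPT$, the run is not aborted.
\end{lemma}
\begin{proof}
We use induction, assuming that $p(V)\leq L/2$ and $q_0\leq k$ at the start of a phase. Whenever $p(V)\leq L$, we have $|Z|\leq q_0/4$, since every marked node has price larger than $4L/q_0$.

Suppose that $p(V)\leq L$ holds before some move, and consider the moves of the phase up to and including this one. Their number is at most $q_0\leq k$. Only a marking can increase $q$, and it does so by at most one. Hence their total gain is at most $q_0+|Z|\leq5q_0/4$, and their total cost is at most $35L$. Whenever a price is raised, the old price is part of the cost of the move. By Lemma~\ref{lem.prune}(ii), each move raises at most $2k$ prices. Therefore, after the move,
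\[
p(V)\leq\frac L2+35L\eta+2k^2\delta=L.
\]
Thus $p(V)\leq L$ throughout the phase. At its end we have $q\leq q_0/2+q_0/4$, and halving restores $p(V)\leq L/2$. This completes the induction.

Now let $L\geq\OPT$. In Step~3, Lemma~\ref{lem.forestguide} provides a guide of cost at most $2L$, and $q_0/2<q-|Z|\leq q_0$. We apply Theorem~\ref{thm.density} with $\mu=2L/(q-|Z|)$. Since $7\mu<28L/q_0$ and $2\mu\geq4L/q_0$, the required candidate exists.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.forest}]
Consider a run that is not aborted. By Lemmas~\ref{lem.phase} and~\ref{lem.prune}(iii), it reaches $q=0$ within $P=\lceil\log_{4/3}k\rceil$ phases. All components of $F-\rho$ are then inactive, so $F$ has an edge leaving every active set. The original weight of a node is included in the cost of the move that first uses it. (A node marked in Step~1 has positive price, so it has been used before.) Hence the original weight of $V(F)$ is at most $35PL$.

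Suppose that the price of $v$ is raised $j\geq1$ times. It is halved at most $P$ times, so
\[
\delta(1+\eta)^{j-1}2^{-P}\leq L .
\]
This gives $j=O(\log k)$. The node $v$ is marked at most once in each phase. Consequently
\[
\deg_F(v)\leq\beta(v)\leq b(v)+2+P+2j=b(v)+O(\log k).
\]

We run the algorithm for $L=1/(36P)$ and for each $L\in\{1,2,4,\ldots\}$ with $L\leq2w(V)$, and return the lightest output. Each run makes at most $kP$ moves, so the total time is polynomial. If $\OPT=0$, the first run returns a solution of weight less than one, and hence of weight zero. Otherwise some run has $\OPT\leq L\leq2\,\OPT$, and it returns a solution of weight at most $70P\cdot\OPT$.
\end{proof}

\section{Conclusion}\label{sec.conclusion}

We have shown that node-weighted Steiner trees can be approximated within a logarithmic factor while each degree bound is exceeded by at most one, even in the presence of penalties. The algorithm is combinatorial, and it needs only the labeling procedure and minimum-cost flows.

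Two questions remain. The first is whether the additive $O(\log k)$ for Steiner forests can be reduced to a constant. A path through an inactive component needs two units of degree in that component, whereas a release provides only one. The second is whether degrees $b(v)+1$ can be combined with a constant ratio when only the edges have costs.

\begin{thebibliography}{99}\setlength{\itemsep}{0pt}

\bibitem{AAFPW97}
J.~Aspnes, Y.~Azar, A.~Fiat, S.~Plotkin, and O.~Waarts.
On-line routing of virtual circuits with applications to load balancing and machine scheduling.
\emph{J. ACM}, 44(3):486--504, 1997.

\bibitem{BHL13}
M.~Bateni, M.~Hajiaghayi, and V.~Liaghat.
Improved approximation algorithms for (budgeted) node-weighted Steiner problems.
In \emph{ICALP}, 2013. arXiv:1304.7530.

\bibitem{BFW26}
S.~Bhattacharya, E.~Farokhnejad, and H.~Wang.
Additive one approximation for minimum degree spanning tree: Breaking the $O(mn)$ time barrier.
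arXiv:2602.23448, 2026.

\bibitem{CN06}
J.~Chuzhoy and J.~Naor.
Covering problems with hard capacities.
\emph{SIAM J. Comput.}, 36(2):498--515, 2006.

\bibitem{DS14}
I.~Dinur and D.~Steurer.
Analytical approach to parallel repetition.
In \emph{STOC}, 2014.

\bibitem{FR94}
M.~F\"urer and B.~Raghavachari.
Approximating the minimum-degree Steiner tree to within one of optimal.
\emph{J. Algorithms}, 17(3):409--423, 1994.

\bibitem{Goemans06}
M.~X. Goemans.
Minimum bounded degree spanning trees.
In \emph{FOCS}, 2006.

\bibitem{GW95}
M.~X. Goemans and D.~P. Williamson.
A general approximation technique for constrained forest problems.
\emph{SIAM J. Comput.}, 24(2):296--317, 1995.

\bibitem{GK99}
S.~Guha and S.~Khuller.
Improved methods for approximating node weighted Steiner trees and connected dominating sets.
\emph{Inform. and Comput.}, 150(1):57--74, 1999.

\bibitem{GKLLVX20}
X.~Guo, G.~Kortsarz, B.~Laekhanukit, S.~Li, D.~Vaz, and J.~Xian.
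On approximating degree-bounded network design problems.
In \emph{APPROX/RANDOM}, 2020. arXiv:1907.11404.

\bibitem{KR95}
P.~N. Klein and R.~Ravi.
A nearly best-possible approximation algorithm for node-weighted Steiner trees.
\emph{J. Algorithms}, 19(1):104--115, 1995.

\bibitem{Knuth77}
D.~E. Knuth.
A generalization of Dijkstra's algorithm.
\emph{Inform. Process. Lett.}, 6(1):1--5, 1977.

\bibitem{KSS13}
J.~K\"onemann, S.~Sadeghian, and L.~Sanit\`a.
An LMP $O(\log n)$-approximation algorithm for node weighted prize collecting Steiner tree.
In \emph{FOCS}, 2013.

\bibitem{LNSS09}
L.~C. Lau, J.~Naor, M.~R. Salavatipour, and M.~Singh.
Survivable network design with degree or order constraints.
\emph{SIAM J. Comput.}, 39(3):1062--1087, 2009.

\bibitem{LS13}
L.~C. Lau and M.~Singh.
Additive approximation for bounded degree survivable network design.
\emph{SIAM J. Comput.}, 42(6):2217--2242, 2013.

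\bibitem{RMRRH93}
R.~Ravi, M.~V. Marathe, S.~S. Ravi, D.~J. Rosenkrantz, and H.~B. Hunt~III.
Many birds with one stone: Multi-objective approximation algorithms.
In \emph{STOC}, 1993.

\bibitem{RMRRH01}
R.~Ravi, M.~V. Marathe, S.~S. Ravi, D.~J. Rosenkrantz, and H.~B. Hunt~III.
Approximation algorithms for degree-constrained minimum-cost network-design problems.
\emph{Algorithmica}, 31(1):58--78, 2001.

\bibitem{SL15}
M.~Singh and L.~C. Lau.
Approximating minimum bounded degree spanning trees to within one of optimal.
\emph{J. ACM}, 62(1), Article 1, 2015.

\bibitem{Wolsey82}
L.~A. Wolsey.
An analysis of the greedy algorithm for the submodular set covering problem.
\emph{Combinatorica}, 2(4):385--393, 1982.

\end{thebibliography}

\end{document}
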